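\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\newtheorem*{nott}{Notation}
\setenumerate[1]{font=\bfseries,label=\Roman*.}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\He}{He}

\title{The Higher Waists of High-Dimensional Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute Gromov's $p$-th waist of the round sphere $\Sp^n$, in every fixed codimension $k$, when $n\to\infty$ and $n^{D-1}\ll p\ll n^{D}$. It is asymptotic to $D^{k/2}$ times the volume of an equator, which is the square root of the B\'ezout bound. We deduce this from an asymptotically sharp inequality for tubular neighborhoods, which extends the waist of the sphere theorem to families with many parameters. In codimension one we also determine the $p$-th waist up to a universal factor for all $n$ and $p$. As a consequence, the constant in the Weyl law for the volume spectrum lies between $(0.7-o(1))\sqrt{n/e}$ and $(1+o(1))\sqrt{n/e}$.
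\end{abstract}

\section{Introduction}

Almgren proved that a family of cycles which sweeps out the round sphere contains a cycle at least as large as an equator \cite{alm65,pitts,grfil}. Gromov's waist theorem \cite{grwst,memwst} goes further: every continuous map $\Sp^n\to\R^k$ has a fiber whose tubular neighborhoods are at least as large as those of $\Sp^{n-k}$. For fixed $k$ and large $n$, this is concentration of measure in codimension $k$. With that regime in view, Memarian \cite{memuc} proved a waist inequality for the unit spheres of uniformly convex spaces. Klartag \cite{kla17} treated convex bodies.

For Gromov the waist is the first term of a sequence, a nonlinear analogue of the spectrum of the Laplacian \cite[Section 8]{grwst}. The $p$-th term $\omega_{p,k}$ is now called the $p$-width, and the sequence is called the volume spectrum. For fixed $n$ it grows like $p^{k/n}$ \cite{grwst,guth} and satisfies a Weyl law \cite{lmn,gl,staffa,weylk}. These results involve undetermined constants depending on $n$. The whole sequence is known for $\Sp^2$ \cite{cm} and for some other surfaces \cite{mk,sun}. For $n\geq 3$, to our knowledge, only initial terms have been computed (see \cite{nurser} for $\Sp^3$), and no Weyl constant is known.

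In this paper we compute the higher waists of $\Sp^n$ for fixed $k$ and $n\to\infty$. We first say which families are considered.

\begin{nott}
$A+r$ is the set of points at distance at most $r$ from $A$. We write $\mu$ for the uniform probability measure on $\Sp^n$, $|\Sp^n|$ for the volume of $\Sp^n$, and $\gamma_n$ for the standard Gaussian measure on $\R^n$. We put
$$\Gamma_k(r)=\gamma_k\{z\in\R^k:|z|\leq r\}.$$
Cohomology has coefficients in $\Z_2$, and $k$ always denotes the codimension.
\end{nott}

\begin{de}[$p$-families]
Let $X$ be a compact polyhedron and let $\alpha\in H^k(X)$ satisfy $\alpha^p\neq0$. A compact $k$-dimensional polyhedron $Y\subset X$ is \emph{essential} if $\alpha|_Y\neq0$. Let $\Omega$ be $\Sp^n$ or $\R^n$. A closed set $A\subset X\times\Omega$, with slices $A_x\subset\Omega$, is a \emph{$p$-family of codimension $k$} if for every essential $Y$ and every continuous $\sigma:Y\to\Omega$ there is $x\in Y$ with $\sigma(x)\in A_x$.
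\end{de}

\begin{ex}\label{grass}
Let $f:\Sp^n\to\R^{p+k}$ be continuous. Let $X$ be the Grassmannian of linear subspaces $E\subset\R^{p+k}$ of codimension $k$, and let $\alpha$ be the top Stiefel--Whitney class of the bundle $E^\perp$. Then $\alpha^p\neq0$, and the sets $A_E=f^{-1}(E)$ form a $p$-family. Indeed, if $\sigma(E)\notin A_E$ for all $E\in Y$, projecting $f(\sigma(E))$ to $E^\perp$ gives a nowhere vanishing section over $Y$.
\end{ex}

\begin{theo}\label{tubes}
Let $k,D\geq1$ be integers and $\eps>0$. There is $K=K(k,D,\eps)$ such that the following holds for $n\geq K$.
\begin{enumerate}
\item If $p\geq Kn^{D-1}$, every $p$-family of codimension $k$ in $\Sp^n$ has a member with
$$\mu\Big(A_x+\frac{r}{\sqrt{nD}}\Big)\geq\Gamma_k(r)-\eps\qquad\text{for all }r>0.$$
\item If $p\leq n^D/K$, there is a $p$-family as in Example \ref{grass} for which the left side is at most $\Gamma_k(r)+\eps$, for all $x$ and all $r>0$.
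\end{enumerate}
\end{theo}

The case $D=1$ corresponds to the limit of Gromov's theorem. The next theorem concerns the volumes of mod $2$ cycles. The definition of $\omega_{p,k}$ is recalled in Section \ref{prelim}.

\begin{theo}\label{volumes}
Let $k,D\geq1$ be integers and $\eps>0$. There is $K=K(k,D,\eps)$ such that the following holds for $n\geq K$.
\begin{enumerate}
\item If $p\geq Kn^{D-1}$, then $\omega_{p,k}(\Sp^n)\geq(D^{k/2}-\eps)\,|\Sp^{n-k}|$.
\item If $p\leq n^D/K$, then $\omega_{p,k}(\Sp^n)\leq(D^{k/2}+\eps)\,|\Sp^{n-k}|$.
\end{enumerate}
\end{theo}

Let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\dots$ be the eigenvalues of the Laplacian of $\Sp^n$. When $n^{D-1}\ll p\ll n^D$ we have $\lambda_p=D(D+n-1)$, so Theorem \ref{volumes} says that
$$\frac{\omega_{p,k}}{\omega_{1,k}}\sim\Big(\frac{\lambda_p}{\lambda_1}\Big)^{k/2}.$$
Thus Gromov's analogy between the two spectra becomes an identity in the limit. In codimension one the identity holds up to a universal factor, with no restriction on $n$ or $p$. Let
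$$a(n)=\lim_{p\to\infty}\omega_{p,1}(\Sp^n)\,p^{-1/n}\,|\Sp^n|^{-(n-1)/n}$$
be the Weyl constant, which by \cite{lmn} is the same for all compact $n$-manifolds. Its computation is part of the first open question of \cite{lmn}.

\begin{theo}\label{codimone}
There is a universal constant $C$ such that for all $n\geq2$ and $p\geq1$,
$$0.7\,\sqrt{\frac{\lambda_p}{\lambda_1}}\;\leq\;\frac{\omega_{p,1}(\Sp^n)}{|\Sp^{n-1}|}\;\leq\;C\sqrt{\frac{\lambda_p}{\lambda_1}}.$$
Moreover $(0.7-o(1))\sqrt{n/e}\leq a(n)\leq(1+o(1))\sqrt{n/e}$ as $n\to\infty$.
\end{theo}

Section \ref{prelim} collects the results we quote, and Section \ref{scheme} outlines the main argument. Sections \ref{frozen} to \ref{lowervol} prove the lower bounds of Theorems \ref{tubes} and \ref{volumes}, and Section \ref{upper} proves the upper bounds. The last section proves Theorem \ref{codimone} and lists what remains open.

\section{Preliminaries}\label{prelim}

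\subsection{Sweepouts}
Let $1\leq k<n$. The space of mod $2$ flat cycles of dimension $n-k$ in $\Sp^n$ is weakly equivalent to $K(\Z_2,k)$ \cite{alm62}. Its fundamental class $\bar\alpha$ assigns to a $k$-cycle of cycles the degree of the $n$-cycle which they sweep out. A \emph{$p$-sweepout} is a flat-continuous family $\Phi$ of cycles, parametrized by a compact polyhedron, such that $(\Phi^*\bar\alpha)^p\neq0$ and mass does not concentrate. The last condition means that the mass of $\Phi(x)$ in balls of radius $r$ tends to $0$ with $r$, uniformly. With $\M$ denoting mass,
$$\omega_{p,k}(\Sp^n)=\inf_\Phi\,\sup_x\,\M(\Phi(x)).$$
We use two known facts. The first is Almgren's theorem, $\omega_{1,k}(\Sp^n)=|\Sp^{n-k}|$ \cite{alm65,pitts,grfil}. The second is that the infimum may be restricted to families which are continuous for the mass norm \cite[Section 2]{lmn}.

\begin{lem}[Lusternik--Schnirelmann]\label{ls}
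Let $\alpha\in H^k(X)$ with $\alpha^p\neq0$. Let $\kappa$ be a continuous map from $X$ to a metric space of covering dimension at most $\Delta$. Let $\delta>0$, and suppose $M=\lfloor p/(\Delta+1)\rfloor\geq1$. Then there is an open set $X'\subset X$ with $\operatorname{diam}\kappa(X')\leq\delta$ such that, among any $M$ open sets covering $X'$, one contains an essential polyhedron.
\end{lem}

\begin{proof}
If two classes vanish on two open sets respectively, their product vanishes on the union. Cover $\kappa(X)$ by $\Delta+1$ collections, each consisting of disjoint open sets of diameter at most $\delta$. Since $\alpha^{M(\Delta+1)}\neq0$, one of these sets has a preimage $X'$ on which $\alpha^M\neq0$. If $M$ open sets cover $X'$, then $\alpha$ is nonzero on one of them, hence on a polyhedral $k$-cycle in it.
\end{proof}

\subsection{Gaussian analysis and concentration}
See \cite{np} for the following facts. Every $h\in L^2(\gamma_n)$ has a chaos expansion $h=\sum_dI_d(q_d)$, where $q_d\in(\R^n)^{\otimes d}$ is symmetric and $\|I_d(q)\|_2^2=d!\,|q|^2$. One has $\int|\nabla h|^2d\gamma_n=\sum_d d\,\|I_d(q_d)\|_2^2$. The product $I_d(q)I_e(q')$ is a combination of the terms $I_{d+e-2r}(q\otimes_rq')$, with coefficients independent of $n$. Here $\otimes_r$ is the contraction of $r$ indices, and $I$ symmetrizes its argument. On polynomials of bounded degree, the norms of $L^s(\gamma_n)$, $1\le s<\infty$, are equivalent, with constants independent of $n$.

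The letter $\xi$ denotes a standard Gaussian vector. For $0<\rho<1$, the operator
$$T_\rho h(y)=\E\,h\big(\rho y+\sqrt{1-\rho^2}\,\xi\big)$$
multiplies the $d$-th chaos by $\rho^d$. A change of variables and the Cauchy--Schwarz inequality give the dimension-free Harnack inequality
\begin{equation}\label{harnack}
|T_\rho h(y+w)|^2\leq\exp\Big(\frac{\rho^2|w|^2}{1-\rho^2}\Big)\,T_\rho(h^2)(y).
\end{equation}

We also need Milman's form of Dvoretzky's theorem \cite{ms}.

\begin{lem}[Milman]\label{milman}
There is a universal $c>0$ with the following property. Let $F$ be a Lipschitz function on the unit sphere of $\R^N$, with mean $\bar F$. Let $0<\delta<1$ and $1\le l\leq c\,\delta^2N/\log(3/\delta)$. Then the $l$-dimensional subspaces on whose unit sphere $F\leq\bar F+\delta\Lip(F)$ form a set of positive measure.
\end{lem}

\section{Scheme of the proof of Theorem \ref{tubes}}\label{scheme}

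Taking cones replaces the sphere by Gaussian space. Part I is then proved as follows.
\begin{itemize}
\item Run a Brownian motion, and allow $k$ directions to be frozen at each instant. Over any essential polyhedron, the process can be steered into some member of the family (Section \ref{frozen}). This step takes the place of the convex partitions of \cite{grwst,memuc}.
\item As $n\to\infty$, the distance to $A_x$ becomes a function of independent Gaussian variables, each of which is a polynomial of some degree (Section \ref{poly}).
\item The variables of degree less than $D$ depend on about $n^{D-1}$ parameters. As $p$ is much larger, we can pass to a subfamily on which they do not depend on $x$, and then prescribe their values (Section \ref{lowertubes}).
\item The Brownian increment at time $t$ acts on a variable of degree $d$ with weight $t^{d-1}$. So freezing acts on the remaining variables for an effective time of at most $\int_0^1t^{D-1}dt=1/D$. A comparison argument turns this into the sharp estimate (Section \ref{compar}).
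\end{itemize}
For Part II we use zero sets of $k$ polynomials taken from a random space of harmonic polynomials of degree $D$.

\section{Brownian motion with $k$ frozen directions}\label{frozen}

\begin{de}[controls]
Let $B$ be a standard Brownian motion in $\R^n$. A \emph{control} is a progressively measurable process $\Pi_t$ of orthogonal projections of rank at most $k$. We put
$$w_t=\int_0^t\Pi_s\,dB_s,\qquad a_t=B_t-w_t.$$
\end{de}

We have $\E|w_t|^2\leq kt$. By the Burkholder--Davis--Gundy inequality, each moment of $|w_t|/\sqrt t$ is bounded independently of $t$, of $n$ and of the control. Such processes represent mean curvature flow in codimension $k$ \cite{st}. Klartag \cite{kla18} used a related process to estimate tubes around complex varieties. The next proposition is in the spirit of the Morse index bounds for min-max critical points \cite{laz}.

\begin{prop}\label{stoch}
Let $Y$ be a compact $k$-dimensional polyhedron, and let $(x,y)\mapsto f_x(y)$ be bounded and continuous on $Y\times\R^n$. Put $m(f)=\inf_\sigma\max_xf_x(\sigma(x))$, the infimum being over continuous maps $\sigma:Y\to\R^n$. Then
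$$\max_{x\in Y}\ \sup_\Pi\ \E f_x(a_1)\geq m(f).$$
\end{prop}

\begin{proof}
Since $\E|a_1|^2\leq n$ for all controls, the supremum is continuous in $x$, and it passes to the limit under bounded locally uniform convergence of $f$. Approximating $f$ from above, we may assume that it is Lipschitz in $(x,y)$.

The function $V_x(t,y)=\sup_\Pi\E f_x(y+a_t)$ is bounded, Lipschitz in $(x,y)$ and H\"older in $t$. By dynamic programming \cite{krylov}, for every fixed projection $\Pi$ of rank at most $k$,
$$V_x(t+\tau,y)\geq\E\,V_x\big(t,y+(I-\Pi)B_\tau\big).$$
This inequality survives convolution in $(t,y)$. So, given $\eps>0$, there is a function $F_x(t,y)$, $0\le t\le 1$, with $|F-V|\leq\eps$, whose derivatives of each order in $(t,y)$ are bounded and Lipschitz in $x$, and such that
\begin{equation}\label{super}
\partial_tF\geq\tfrac12\tr\big((I-\Pi)\nabla^2F\big)\qquad\text{whenever }\operatorname{rank}\Pi\leq k.
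\end{equation}
We claim that for all small $\tau$ and all $t\in[\tau,1]$,
\begin{equation}\label{step}
m(F(t-\tau))\leq m(F(t))+2n\eps\tau.
\end{equation}
Summing \eqref{step} and then using $\sigma=0$ gives $m(f)\leq\max_xV_x(1,0)+(2n+2)\eps$, which proves the proposition.

To prove \eqref{step}, take a Lipschitz map $\sigma$; such maps suffice to compute $m$. Let $b(x)$, $\ell(x)$ and $H(x)$ be the time derivative, the gradient and the Hessian of $F_x$ at $(t,\sigma(x))$. On the open set $Y'=\{b<-n\eps/2\}$, the matrix $H$ has at least $k+1$ eigenvalues less than $-\eps$. Otherwise the projection onto their eigenspaces would violate \eqref{super}.

The positive part $N=(-H-\eps I)_+$ is Lipschitz in $x$, and $NH$ has rank at least $k+1$ on $Y'$. Consider the equation $N(\ell+Hc)=0$ for $(x,c)\in Y'\times\R^n$. Locally it expresses $k+1$ coordinates of $c$ as Lipschitz functions of $x$ and of the other coordinates, that is, of $n-1$ real parameters. Hence there are arbitrarily small $c$ for which it has no solution $x\in Y'$. For such $c$ put
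$$v=-\frac{N(\ell+Hc)}{|N(\ell+Hc)|}.$$
This is a continuous unit vector on $Y'$, and $\langle Hv,v\rangle\leq-\eps$. Also $\langle\ell+Hc,v\rangle\leq0$, so $\langle\ell,v\rangle\leq C|c|$. In this proof $C$ depends only on $F$.

Let $\theta:Y\to[0,1]$ be continuous, supported in $Y'$ and equal to $1$ where $b\leq-n\eps$. If $r>0$ is small in terms of $F$ and $\eps$, Taylor's formula gives
$$F_x(t-\tau,\sigma+r\theta v)\leq F_x(t,\sigma)+Cr|c|+\Big[-\frac\eps4r^2\theta^2-\tau b+C\tau r\theta+C\tau^2\Big].$$
Where $b\geq-n\eps$, the bracket is at most $n\eps\tau+(C+C^2/\eps)\tau^2$. Elsewhere $\theta=1$, and the bracket is negative for small $\tau$. So for $\tau$ small, independently of $t$ and $\sigma$, the bracket is at most $2n\eps\tau$. Letting $c\to0$ proves \eqref{step}.
\end{proof}

\begin{cor}\label{test}
Let $A\subset X\times\R^n$ be a $p$-family of codimension $k$. Let $h_x(y)\geq0$ be bounded, continuous in $(x,y)$, $1$-Lipschitz in $y$ and zero on $A$. Let $\Theta:\R^n\to\R^n$ be continuous, and put $\eps_\rho=\sqrt{k(1-\rho^2)}$. Then the open set
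$$O(\rho,\Theta)=\big\{x\in X:\ \inf_\Pi\,\E\,(T_\rho h_x)(\Theta(a_1))>\eps_\rho\big\}$$
contains no essential polyhedron.
\end{cor}

\begin{proof}
Let $Y$ be essential and $\sigma:Y\to\R^n$ continuous. The function $f_x(y)=-h_x(\rho\sigma(x)+\sqrt{1-\rho^2}\,y)$ has $m(f)=0$, by the definition of a $p$-family. By Proposition \ref{stoch}, $\sup_\Pi\E f_x(a_1)=0$ for some $x\in Y$. Since $\E|B_1-a_1|\leq\sqrt k$, this $x$ satisfies $T_\rho h_x(\sigma(x))\leq\eps_\rho$. As $\sigma$ is arbitrary, $m(-(T_\rho h)\circ\Theta)\geq-\eps_\rho$. Now apply the proposition a second time.
\end{proof}

\section{Polynomials of bounded degree in many variables}\label{poly}

This section puts known ideas in the form we need. They are the fourth moment theorem of Nualart and Peccati \cite{nup}, its refinements (see \cite{np}), and the decompositions of polynomials due to Kane \cite{kane} and to De and Servedio \cite{ds}.

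Fix a sequence of dimensions $n=n_i$ and a nonprincipal ultrafilter on the indices $i$. Functions, tensors and controls on $\R^n$ now stand for sequences, and the index is suppressed. The symbols $\lim$ and $o(1)$ refer to the ultrafilter.

Consider the sequences of polynomials of bounded degree which are bounded in $L^2(\gamma_n)$. Call such a sequence \emph{null} if its norm tends to $0$, and let $\mathcal A$ be the quotient by the null sequences. By the equivalence of norms $\mathcal A$ is an algebra, and multiplication is continuous in bounded degree. For the scalar product $\lim\langle\cdot,\cdot\rangle$ it is the algebraic orthogonal sum of the Hilbert spaces $\mathcal C_d$ of sequences in the $d$-th chaos. For $G\in\mathcal C_r$ and $G'\in\mathcal C_s$, let $G\diamond G'$ be the component of $GG'$ in $\mathcal C_{r+s}$. On tensors, this is the symmetrized tensor product.

\begin{de}[primitive elements]
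For $d\geq1$, let $\mathcal P_d\subset\mathcal C_d$ be the orthogonal complement of all the products $\mathcal C_r\diamond\mathcal C_{d-r}$, $0<r<d$. Its elements are called \emph{primitive of degree $d$}.
\end{de}

Write $\|q\|_r$ for the operator norm of a tensor $q$ of order $d$, regarded as an $n^r\times n^{d-r}$ matrix. Then $I_d(q)$ is primitive if and only if $\lim\|q\|_r=0$ for $0<r<d$.

We call a sequence of random vectors $W$ a \emph{shift} if each moment of $|W|$ is bounded. A shift may depend on $\xi$ in any way. Let $\He_\nu$ denote the monic Hermite polynomial with multi-index $\nu$.

\begin{lem}\label{prim}
Let $Q=(Q_1,\dots,Q_m)$ be orthonormal primitive elements of degrees $d_1,\dots,d_m$.
\begin{enumerate}
\item $\langle\nabla Q_j,\nabla Q_l\rangle=d_j\delta_{jl}$ in $\mathcal A$.
\item $\He_\nu(Q)\in\mathcal C_{d}$ with $d=\sum\nu_jd_j$, and $Q$ converges in law to $\gamma_m$.
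\item For any shifts $W,W'$ and any null polynomial $R$, the following hold at $y=\xi+W$, in every $L^s$ with $s<\infty$:
$$R(y)=o(1),\qquad\|\nabla^2Q_j(y)\|_{\rm op}=o(1),$$
$$Q_j(y+W')=Q_j(y)+\langle\nabla Q_j(y),W'\rangle+o(1).$$
Also $Q_j(y)$ and $|\nabla Q_j(y)|$ have bounded moments. These estimates depend on the shifts only through their moments.
\end{enumerate}
\end{lem}

\begin{proof}
Write $Q_j=I_{d_j}(q_j)$. For $0<r<d_j$ we have $|q_j\otimes_rq_l|\leq\|q_j\|_r|q_l|\to0$. The product formula expresses $\langle\nabla Q_j,\nabla Q_l\rangle$ through the contractions with $r\geq1$. Only the constant term $r=d_j=d_l$ survives, and this gives I. In the same way, the matrix $(\nabla^2Q_j)^2$ is expressed through the $q_j\otimes_rq_j$ with $0<r<d_j$. So the polynomial $\tr\big((\nabla^2Q_j)^4\big)$, which dominates $\|\nabla^2Q_j\|_{\rm op}^4$, is null.

The operator $\mathcal L=\Delta-\langle y,\nabla\rangle$ acts on $\mathcal C_d$ as multiplication by $-d$. By I and the chain rule, for every polynomial $\pi$,
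$$\mathcal L(\pi(Q))=\sum_jd_j\big(\partial_j^2\pi(Q)-Q_j\,\partial_j\pi(Q)\big)\quad\text{in }\mathcal A.$$
So $\He_\nu(Q)$ is an eigenvector with eigenvalue $-\sum\nu_jd_j$. In particular its mean tends to $0$ if $\nu\neq0$. Thus the moments of $Q$ tend to those of $\gamma_m$, and II follows.

For any polynomial $R$, Taylor's formula gives $|R(\xi+W)|\leq\sum_l|\nabla^lR(\xi)|\,|W|^l$, and $\E|\nabla^lR(\xi)|^2\leq(\deg R)^l\|R\|_2^2$. Hence $\E|R(\xi+W)|\leq C\|R\|_2$, where $C$ depends only on $\deg R$ and on the moments of $|W|$. Apply this to powers of $R$, $Q_j$, $|\nabla Q_j|^2$ and $\tr\big((\nabla^2Q_j)^4\big)$. The expansion of $Q_j(y+W')$ then follows from Taylor's formula with integral remainder.
\end{proof}

Choose an orthonormal basis of each $\mathcal P_d$, and let $(Q_j)$ be their union. The elements $\He_\nu(Q)$ are orthogonal by Lemma \ref{prim}. Those which lie in $\mathcal C_d$ span a dense subspace of it. This follows by induction on $d$, because $\mathcal C_d$ is the closed span of $\mathcal P_d$ and of products of elements of lower degree, and because
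\begin{equation}\label{wick}
\He_\nu(Q)\diamond\He_{\nu'}(Q)=\He_{\nu+\nu'}(Q).
\end{equation}

Now let $h:\R^n\to[0,L]$ be a sequence of $1$-Lipschitz functions. The part of $h$ of degree greater than $d$ has norm at most $d^{-1/2}$. So $h$ defines an element of the completion of $\mathcal A$, which we expand as $\sum c_\nu\He_\nu(Q)$. Put
$$\phi=\sum c_\nu\He_\nu .$$
This is a function of countably many independent standard Gaussian variables, and we call it the \emph{limit of $h$}. By construction, for every polynomial $\pi$,
\begin{equation}\label{isom}
\lim\|h-\pi(Q)\|_2=\|\phi-\pi\|_2 .
\end{equation}
Hence $h$ converges in law to $\phi$, and $0\leq\phi\leq L$.

Let $\widehat T_\rho$ be the operator which acts as $T_{\rho^{d_j}}$ in the $j$-th variable. By Lemma \ref{prim}, $T_\rho(\pi(Q))=(\widehat T_\rho\pi)(Q)$ and $|\nabla(\pi(Q))|^2=\sum d_j(\partial_j\pi)^2(Q)$ in $\mathcal A$. The operator $\nabla T_\rho$ is bounded on $L^2$, uniformly in $n$. So \eqref{isom} shows that $|\nabla T_\rho h|^2$ converges in law to $\sum d_j(\partial_j\widehat T_\rho\phi)^2$. Therefore
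\begin{equation}\label{lip}
\sum_jd_j\,(\partial_j\widehat T_\rho\phi)^2\leq1\qquad\text{almost surely.}
\end{equation}

\section{A comparison lemma}\label{compar}

By a \emph{cutoff} we mean a smooth nonincreasing function $\chi:[0,\infty)\to[0,1]$ which has compact support and equals $1$ near $0$. The next lemma is where the constant $D$ appears. It is modelled on the differential inequality of Ambrosio and Soner \cite{as} for the distance to a mean curvature flow. It is important that $C_0$ does not depend on $m$.

\begin{lem}\label{comparison}
Let $\chi$ be a cutoff and $\eta>0$. There is $C_0=C_0(\chi,\eta,k,D)$ with the following property. Let $Z=(Z_1,\dots,Z_m)$ be orthonormal primitive elements of degrees $d_j\geq D$. Let $\psi\geq0$ be a smooth function on $\R^m$, bounded together with its derivatives, with $\sum d_j(\partial_j\psi)^2\leq1$. Then for every sequence of controls,
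$$\int\chi(\psi)\,d\gamma_m\;\geq\;\int\chi\Big(\frac{|z|}{\sqrt D}\Big)d\gamma_k(z)-\eta-C_0\lim\E\,\psi(Z(a_1)).$$
\end{lem}

\begin{proof}
\emph{The process.} Put $S=S_t=\operatorname{diag}(t^{(d_j-D)/2})$, and let $z_t\in\R^m$ have coordinates $d_j^{-1/2}\,t^{d_j/2}Z_j(a_t/\sqrt t)$. As a function of $(t,a_t)$, each coordinate is annihilated by $\partial_t+\frac12\Delta$. The vector $a_t/\sqrt t$ is a standard Gaussian vector plus a shift, uniformly in $t$. Apply It\^o's formula and Lemma \ref{prim}. The drift of a coordinate is $-\frac12\tr(\Pi\nabla^2)$ applied to it, and this is $o(1)$. The covariance rate of $z_t$ is $J(I-\Pi)J^T$, where the Jacobian matrix $J$ satisfies $JJ^T=t^{D-1}S^2+o(1)$. Write $J=(JJ^T)^{1/2}O$ with $\|O\|_{\rm op}\leq1$, and put $P=O\Pi O^T$. The covariance rate becomes
\begin{equation}\label{cov}
t^{D-1}S(I-P)S+o(1),\qquad 0\leq P\leq I,\quad\tr P\leq k.
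\end{equation}
The errors are small in $L^1$, uniformly in $t$. For any $P$ as in \eqref{cov}, put
$$\mathcal L_P=\partial_t+\tfrac12t^{D-1}\tr\big(S(I-P)S\,\nabla^2\big).$$

\emph{A supersolution.} The function $\beta(z)=\psi\big((\sqrt{d_j}\,z_j)_j\big)$ is $1$-Lipschitz, and $\beta(z_1)=\psi(Z(a_1))$ at time $1$. Let $G(t,z)$ and $g(t,\varrho)$ be the bounded solutions of the backward heat equations
\begin{align*}
\partial_tG+\tfrac12t^{D-1}\tr(S\,\nabla^2G\,S)&=0,& G(1,\cdot)&=\chi\circ\beta,\\
\partial_tg+\tfrac12t^{D-1}\big(g''+(k-1)g'/\varrho\big)&=0,& g(1,\cdot)&=\chi.
\end{align*}
The second one is the equation for radial functions on $\R^k$. Both solutions are Gaussian convolutions. The values $G(0,0)$ and $g(0,0)$ are the two integrals in the statement.

We have $g'\leq0$. The continuous function $g''-g'/\varrho$ tends to $0$ at infinity and vanishes wherever $g'$ does. By compactness there is $\kappa=\kappa(\chi,\eta,k,D)>0$ such that
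\begin{equation}\label{kappa}
g''-g'/\varrho\leq\eta+\kappa\,(g')^2\qquad\text{on }[0,1]\times[0,\infty).
\end{equation}
Define
$$F(t,z)=\min\Big\{0,\ \inf_{u\in\R^m}\big[G(t,z+S_tu)-g(t,|u|)\big]\Big\},\qquad H=-e^{-\kappa(F-\eta t)}.$$
Fix $t_0>0$. If we take $z+S_tu$ as the parameter, $F$ is an infimum of functions whose first and second derivatives are uniformly bounded on $[t_0,1]\times\R^m$. So $F$ and $H$ are Lipschitz and semiconcave there. We claim that $\mathcal L_PH\leq0$ at every interior point where $F$ is twice differentiable. This amounts to
\begin{equation}\label{want}
\mathcal L_PF\leq\eta+\tfrac\kappa2\,t^{D-1}\big\langle(I-P)S\nabla F,S\nabla F\big\rangle.
\end{equation}
If $F=0$, the point is a maximum and \eqref{want} is clear. If $F<0$, the infimum is attained at some $u=\varrho e$ with $|e|=1$. Minimality in $u$ gives
$$S\nabla G=g'e,\qquad S\,\nabla^2G\,S\geq\Big(g''-\frac{g'}\varrho\Big)e\otimes e+\frac{g'}\varrho I.$$
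With this $u$ kept fixed, the bracket in the definition of $F$ touches $F$ from above. Hence $\nabla F=\nabla G$, $\nabla^2F\leq\nabla^2G$, and
$$\partial_tF=\partial_tG-\partial_tg+\varrho g'\langle S^{-1}\dot Se,e\rangle\leq\partial_tG-\partial_tg.$$
The last step uses $d_j\geq D$. From the two heat equations, and from $g'\leq0$ and $\tr P\leq k$, we get
\begin{align*}
\mathcal L_PF&\leq\tfrac12t^{D-1}\Big[g''+(k-1)\frac{g'}\varrho-\tr\big(P\,S\,\nabla^2G\,S\big)\Big]\\
&\leq\tfrac12t^{D-1}\Big(g''-\frac{g'}\varrho\Big)\langle(I-P)e,e\rangle.
\end{align*}
Together with \eqref{kappa}, this proves \eqref{want}.

\emph{Conclusion.} Since $H$ is semiconcave, $\mathcal L_PH\leq0$ in the sense of distributions. The coefficients do not depend on $z$, so this remains true after mollifying in $z$. Mollifying next in $t$ creates an arbitrarily small error. It\^o's formula and \eqref{cov} now give
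$$\lim\E\,H(1,z_1)\leq\lim\E\,H(t_0,z_{t_0}).$$
We have $F(t_0,z)\leq G(t_0,z)-g(t_0,0)$ and $\E|z_{t_0}|^2=O(t_0)$. Since $\beta(z+u)\leq\beta(z)+|u|$, we also have $0\leq-F(1,z)\leq\min\{1,\Lip(\chi)\beta(z)\}$. Letting $t_0\to0$,
$$e^{-\kappa(G(0,0)-g(0,0))}\leq e^{\kappa\eta}\big(1+e^\kappa\Lip(\chi)\lim\E\,\beta(z_1)\big).$$
Taking logarithms proves the lemma with $C_0=e^\kappa\Lip(\chi)/\kappa$.
\end{proof}

\section{Proof of Theorem \ref{tubes}, Part I}\label{lowertubes}

\begin{prop}\label{functions}
Given $k,D,L,\eps$, there is $K$ with the following property. Let $p\geq Kn^{D-1}$, and let $A$ and $h$ be as in Corollary \ref{test}, with $h\leq L$. Then there is $x\in X$ such that
$$\gamma_n\{h_x\leq r\}\geq\Gamma_k(r\sqrt D)-\eps\qquad\text{for all }r>0.$$
\end{prop}

\begin{proof}
Suppose there is a sequence of counterexamples with $p/n^{D-1}\to\infty$. We use the conventions of Section \ref{poly}.

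\medskip
\emph{Step 1: fixing the variables of low degree.}
Write $h_x=\sum_dI_d(q_{x,d})$. Let $\Lambda_x$ be the block diagonal positive semidefinite matrix on $\bigoplus_{0<r<D}(\R^n)^{\otimes r}$ given by
$$\langle\Lambda_xq,q\rangle=\sum_{d\geq r}|q_{x,d}\otimes_rq|^2\qquad\text{for }q\in(\R^n)^{\otimes r}.$$
It is continuous in $x$, and its trace is at most $DL^2$. Put $\delta=(n^{D-1}/p)^{1/2}$, which tends to $0$. The matrix $\kappa(x)=(\Lambda_x-\delta I)_+$ has rank at most $DL^2/\delta$. So $\kappa$ takes values in a semialgebraic set of dimension $O(n^{D-1}/\delta)=O(\delta p)$. Lemma \ref{ls} gives a set $X'$ and a number $M\to\infty$, and
\begin{equation}\label{close}
\|\Lambda_x-\Lambda_{x'}\|_{\rm op}\leq3\delta\qquad\text{for }x,x'\in X'.
\end{equation}
Fix $x^0\in X'$. For $r<D$, the quadratic form $I_r(q)\mapsto\lim\langle\Lambda_{x^0}q,q\rangle$ on $\mathcal P_r$ has finite trace. So the orthogonal complement of its kernel is separable. List orthonormal bases of these complements as $U_1,U_2,\dots$, and fix representing sequences. If the list has fewer than $m$ terms, ``the first $m$ terms'' below means the whole list.

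\medskip
\emph{Step 2: choice of $x$.}
For $u\in\R^m$ define
$$\Theta_u(y)=y+\sum_{j\leq m}\frac{u_j-U_j(y)}{\deg U_j}\,\nabla U_j(y).$$
Enumerate the triples $(\rho,m,u)$ with $\rho$ and $u$ rational. By Lemma \ref{ls} and Corollary \ref{test}, there is $x\in X'$ which lies outside $O(\rho,\Theta_u)$ for the first $M$ triples. Put $h=h_x$. Since $M\to\infty$, for each rational triple there is a sequence of controls with
\begin{equation}\label{hit}
\lim\E\,(T_\rho h)(\Theta_u(a_1))\leq2\eps_\rho .
\end{equation}

Complete $(U_j)$ to orthonormal bases of the spaces $\mathcal P_d$, and let $\phi$ be the limit of $h$. Let $Q=I_r(q)$ be a basis vector of degree $r<D$ other than the $U_j$. By \eqref{close}, $\lim|q_{x,d}\otimes_rq|=0$ for all $d\ge r$. So $h$ is orthogonal to all products $Q\diamond G$, and by \eqref{wick} the corresponding variable does not occur in $\phi$. Thus $\phi$ involves only the variables attached to the $U_j$ and to certain basis vectors $Z_1,Z_2,\dots$ of degree at least $D$.

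Let $\phi_m$ be the conditional expectation of $\phi$ given the first $m$ variables of each kind. Put $\psi_m=\widehat T_\rho\phi_m$. This is a smooth function $\psi_m(u,z)$ with values in $[0,L]$ and with bounded derivatives. By Jensen's inequality it satisfies the gradient bound \eqref{lip}.

\medskip
\emph{Step 3: transferring \eqref{hit} to $\psi_m$.}
Let $e_m(u)^2$ be the mean of $\widehat T_\rho\big((\phi-\phi_m)^2\big)$ when the first $m$ variables of low degree are set equal to $u$. The function $e_m$ is continuous, and $\int e_m\,d\gamma_m\leq\|\phi-\phi_m\|_2$. Write $Z=(Z_1,\dots,Z_m)$. We claim that for the controls of \eqref{hit} and all $R>0$,
\begin{equation}\label{transfer}
\lim\E\,\psi_m(u,Z(a_1))\leq2\eps_\rho+\frac{Lk}{R^2}+C(\rho,R)\,e_m(u).
\end{equation}

Take a polynomial $\pi$ close to $\phi$ in $L^2$. Let $Q=(U_1,\dots,U_m,Q')$ be a finite list of basis vectors which contains $Z$ and all the variables of $\pi$. Put $y=\Theta_u(a_1)$. By Lemma \ref{prim}, $y-B_1$ is a shift, and
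\begin{equation}\label{moves}
Q(y)=(u,Q'(a_1))+o(1),\qquad\sum_j\frac{(Q_j'(a_1)-Q_j'(B_1))^2}{\deg Q_j'}\leq|w_1|^2+o(1).
\end{equation}
Both follow from the first order expansion, because the vectors $\nabla Q_j/\sqrt{\deg Q_j}$ are orthonormal up to $o(1)$. Consequently, up to an error which tends to $0$ in probability,
$$\psi_m(u,Z(a_1))=T_\rho h(y)-T_\rho\big(h-\pi(Q)\big)(y)-\widehat T_\rho(\pi-\phi_m)\big(u,Q'(a_1)\big).$$

Consider the second term on the event $|y-B_1|\leq R'$. By \eqref{harnack} and \eqref{isom}, the limit of the integral of its absolute value is at most $C(\rho,R')\|\phi-\pi\|_2$.

Consider the third term on the event that the sum in \eqref{moves} is at most $R^2$. The complement of this event has limiting probability at most $k/R^2$. We apply \eqref{harnack} in each variable, using $\rho^{-2d}-1\geq d(\rho^{-2}-1)$. The square of the third term is then at most
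$$C(\rho,R)^2\ \widehat T_\rho\big((\pi-\phi_m)^2\big)\big(u,Q'(B_1)\big).$$
The vector $Q'(B_1)$ has bounded moments and converges in law to a standard Gaussian vector. So the expectation of this bound converges to the corresponding Gaussian mean. As $\pi\to\phi$, that mean tends to $C(\rho,R)^2e_m(u)^2$, because the kernel of $\widehat T_\rho$ at the fixed point $u$ has bounded density with respect to $\gamma_m$.

Outside the two events we use $\psi_m\leq L$. Letting $\pi\to\phi$ and then $R'\to\infty$ proves \eqref{transfer}.

\medskip
\emph{Step 4: conclusion.}
Fix a cutoff $\chi$ and $\eta>0$. Apply Lemma \ref{comparison} to $\psi_m(u,\cdot)$. With \eqref{transfer}, it gives
$$\int\chi(\psi_m(u,z))\,d\gamma_m(z)\geq\int\chi\Big(\frac{|z|}{\sqrt D}\Big)d\gamma_k-\eta-C_0\Big(2\eps_\rho+\frac{Lk}{R^2}+C(\rho,R)\,e_m(u)\Big).$$
This holds for rational $u$, hence for all $u$ by continuity. Integrate against $d\gamma_m(u)$. Then let $m\to\infty$, $R\to\infty$, $\rho\to1$ and $\eta\to0$, in this order. We obtain
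\begin{equation}\label{final}
\lim\int\chi(h)\,d\gamma_n=\E\,\chi(\phi)\geq\int\chi\Big(\frac{|z|}{\sqrt D}\Big)d\gamma_k .
\end{equation}
By assumption there are radii $r_i<L$ with $\gamma_n\{h\leq r_i\}<\Gamma_k(r_i\sqrt D)-\eps$. Their limit $r$ is positive. If $\chi$ is supported in $[0,r)$, the left side of \eqref{final} is at most $\Gamma_k(r\sqrt D)-\eps$. The right side can be made arbitrarily close to $\Gamma_k(r\sqrt D)$. This is a contradiction.
\end{proof}

\begin{theo}[Gaussian version]\label{gauss}
Given $k,D,\eps$, there is $K$ such that for $p\geq Kn^{D-1}$, every $p$-family of codimension $k$ in $\R^n$ has a member with
$$\gamma_n(A_x+r)\geq\Gamma_k(r\sqrt D)-\eps\qquad\text{for all }r>0.$$
\end{theo}

\begin{proof}
Choose $L>1$ with $\Gamma_k((L-1)\sqrt D)\geq1-\eps/2$. Apply Proposition \ref{functions}, with $\eps/2$, to each of the functions
$$h^j_x(y)=\min\Big\{L,\ \inf_{(x',y')\in A}\big(j\dist(x,x')+|y-y'|\big)\Big\},\qquad j\geq1.$$
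We get points $x_j$, which we may assume converge to some $x$. Let $r<L$. Since $A$ is closed, a point $y$ with $h^j_{x_j}(y)\leq r$ for infinitely many $j$ lies in $A_x+r$. Fatou's lemma gives $\gamma_n(A_x+r)\geq\Gamma_k(r\sqrt D)-\eps/2$. The case $r\geq L$ follows from the case $r=L-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tubes}, Part I]
Let $\widehat A_x\subset\R^{n+1}$ be the cone over $A_x$, origin included. These cones form a $p$-family, since a map which avoids them can be projected radially to the sphere. We have
\begin{equation}\label{cone}
\dist(\xi,\widehat A_x)=|\xi|\,\sin\min\big\{\tfrac\pi2,\ \dist(\xi/|\xi|,A_x)\big\}.
\end{equation}
The vector $\xi/|\xi|$ has law $\mu$, and $|\xi|/\sqrt n\to1$ in probability. Since $\Gamma_k$ is a continuous distribution function, the statement follows from Theorem \ref{gauss}.
\end{proof}

\section{Proof of Theorem \ref{volumes}, Part I}\label{lowervol}

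The mass of a cycle does not control the measure of its neighborhoods. We therefore apply Theorem \ref{gauss} to the set of points where the cycle is dense at a small scale.

Let $\Phi$ be a $p$-sweepout of $\Sp^n$ which is continuous for the mass norm, and put $\alpha=\Phi^*\bar\alpha$. Let $C_x\subset\R^{n+1}$ be the cone over $\Phi(x)$. It has dimension $l=n+1-k$. For $s>0$ put
$$\theta_x(y)=(2\pi s)^{-l/2}\int_{C_x}e^{-|y-z|^2/2s}\,d\mathcal H^l(z).$$
This function and its gradient are continuous in $(x,y)$. Integration in polar coordinates gives
\begin{equation}\label{mass}
\int\theta_x\,d\gamma_{n+1}=\Big(\frac s{1+s}\Big)^{k/2}\,\frac{\M(\Phi(x))}{|\Sp^{n-k}|}.
\end{equation}

\begin{lem}\label{density}
If $Y$ is essential and $\sigma:Y\to\R^{n+1}$ is continuous, then $\max_{x\in Y}\theta_x(\sigma(x))\geq1$.
\end{lem}

\begin{proof}
We apply Almgren's theorem in a sphere of very large dimension. For $N>k$ define a Lipschitz map $\Xi:\R^{n+1}\times\Sp^N\to\Sp^{n+N+1}$ by
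$$\Xi(y,v)=\Big(\frac y{|y|}\sin\varrho,\ v\cos\varrho\Big),\qquad\varrho=\min\{|y|,\pi/2\}.$$
Let $C_x'$ be the image of $C_x\cap\{|z|\leq R\}$ under $z\mapsto(z-\sigma(x))/\sqrt{Ns}$, where $R>\max|\sigma|+\pi\sqrt{Ns}$. Put $\Psi(x)=\Xi_\#(C_x'\times\Sp^N)$. The boundary of this chain has dimension greater than $n$ and is supported in $\Sp^n\times\{0\}$, so it vanishes. Thus $\Psi$ is a flat-continuous family of cycles of codimension $k$. Its mass does not concentrate, since each sphere $\Xi(\{y\}\times\Sp^N)$ has volume $O(r^N)$ in a ball of radius $r$.

The homotopy class of $\Psi$ does not change when $\sigma$ is contracted to $0$. For $\sigma=0$ the construction commutes with the boundary, is bounded for the mass, and sends the fundamental class of $\Sp^n$ to that of $\Sp^{n+N+1}$. Hence $\Psi^*\bar\alpha=\alpha|_Y\neq0$, and
$$|\Sp^{l+N}|\leq\sup_x\M(\Psi(x))\leq|\Sp^N|\,\sup_x\int_{C_x'}\cos^N\!\varrho\ d\mathcal H^l\leq|\Sp^N|\Big(\frac{2\pi}N\Big)^{l/2}\max_x\theta_x(\sigma(x)).$$
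The last step uses $\cos\varrho\leq e^{-|y|^2/2}$. Finally $|\Sp^{l+N}|/|\Sp^N|\sim(2\pi/N)^{l/2}$ as $N\to\infty$.
\end{proof}

Fix $\delta>0$ and $0<s'<s$, and put $v_x=\log(\theta_x+\delta)$. The function $v_x(y)+|y|^2/2s$ is convex, because sums of log-convex functions are log-convex. So $J_x(y)=y+s'\nabla v_x(y)$ is the gradient of a uniformly convex function. It is a homeomorphism of $\R^{n+1}$, and $J_x^{-1}(y)$ is continuous in $(x,y)$. By Lemma \ref{density}, the sets
$$A_x=J_x(\{v_x\geq0\})$$
form a $p$-family. If $v_x(z)\geq0$, then for all $y$,
$$v_x(y)\geq\langle\nabla v_x(z),y-z\rangle-\frac{|y-z|^2}{2s'}\geq-\frac{|y-J_x(z)|^2}{2s'}.$$
Hence $\theta_x+\delta\geq\exp(-\dist(\cdot,A_x)^2/2s')$. Theorem \ref{gauss}, applied with some $\eps'>0$, gives $x$ with
$$\int\theta_x\,d\gamma_{n+1}+\delta\geq\int e^{-|z|^2/2Ds'}d\gamma_k(z)-\eps'=\Big(\frac{Ds'}{1+Ds'}\Big)^{k/2}-\eps'.$$
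Use \eqref{mass}, and let $\delta\to0$ and $s'\to s$. For $p\geq K(k,D,\eps')\,n^{D-1}$ we get
$$\frac{\omega_{p,k}(\Sp^n)}{|\Sp^{n-k}|}\geq\Big(\frac{D(1+s)}{1+Ds}\Big)^{k/2}-\eps'\Big(\frac{1+s}s\Big)^{k/2}.$$
It remains to choose $s$ small, and then $\eps'$ small. \qed

\section{Optimality of the lower bounds}\label{upper}

We prove Part II of Theorems \ref{tubes} and \ref{volumes}. It is enough to treat sequences with $n\to\infty$ and $p/n^D\to0$. For $D=1$, the great subspheres defined by a space of $p+k$ linear forms will do. So let $D\geq2$. For a $k$-tuple $Q$ of forms of degree $D$, let $\mathcal N(Q)\subset\Sp^n$ be its zero set.

\subsection{Choice of the family}
Let $\mathcal H$ be the space of harmonic forms of degree $D$ on $\R^{n+1}$. It lies in the $D$-th chaos, and $\dim\mathcal H\sim n^D/D!$. We regard it as a space of tensors, and consider the $1$-Lipschitz function $F(q)=\max_{0<r<D}\|q\|_r$.

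An $a\times b$ Gaussian matrix has mean operator norm at most $\sqrt a+\sqrt b$. So $F$ has mean $O(n^{(D-1)/2})$ on a standard Gaussian tensor. By Jensen's inequality, the same is true on the projection of this tensor to $\mathcal H$. Thus the mean of $F$ on the unit sphere of $\mathcal H$ is $O(n^{-1/2})$. By Lemma \ref{milman}, there is a set of positive measure of subspaces $V\subset\mathcal H$ of dimension $p+k$ on whose unit sphere $F=o(1)$.

We may also require that every $k$ independent elements of $V$ define a complex variety of codimension $k$. Indeed, a projective variety of dimension at least $n-k$ projects onto $\mathbb{CP}^{n-k}$. So vanishing on it imposes at least $\binom{n-k+D}D$ linear conditions on forms of degree $D$. Since $\mathcal H$ has codimension $O(n^{D-2})$ among all forms, it imposes at least $cn^D$ conditions on harmonic forms. Adding one form at a time, we see that the bad $k$-tuples have codimension at least $cn^D$ in $\mathcal H^k$. The $k$-planes in $V$ depend on $kp=o(n^D)$ parameters, so almost every $V$ contains no bad independent $k$-tuple.

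Fix such a $V$. Let $f:\Sp^n\to\R^{p+k}$ be given by a basis of $V$, and consider the family of Example \ref{grass}. Each member is of the form $\mathcal N(Q)$, where $Q$ is a $k$-tuple in $V$ which is orthonormal in $L^2(\gamma_{n+1})$. Choose one member for each $n$, arbitrarily. By the choice of $V$, the elements $Q_1,\dots,Q_k$ are then primitive of degree $D$. So the limits computed below are uniform over the family.

\subsection{Neighborhoods}
Suppose $\xi$ is within distance $r$ of the cone over $\mathcal N(Q)$. Then $Q(\xi+W)=0$ for some $W$ with $|W|\leq r$, and Lemma \ref{prim} gives $|Q(\xi)|\leq r\sqrt D+o(1)$. Since $Q(\xi)$ converges in law to $\gamma_k$, this event has probability at most $\Gamma_k(r\sqrt D)+o(1)$. By monotonicity the bound is uniform in $r$. With \eqref{cone}, this proves Part II of Theorem \ref{tubes}.

\subsection{Volumes}
Let $\xi_0,\dots,\xi_k$ be independent standard Gaussian vectors in $\R^{n+1}$. By Crofton's formula, $\mathcal H^{n-k}(\mathcal N(Q))/|\Sp^{n-k}|$ is the expected number of zeros in $\mathbb{RP}^k$ of the system
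$$P_j(t)=Q_j(t_0\xi_0+\dots+t_k\xi_k),\qquad1\leq j\leq k.$$
For a unit vector $t$, the value $P_j(t)$ is a primitive element in the variables $(\xi_0,\dots,\xi_k)$. Moreover $\E\,P_j(t)P_l(t')=\delta_{jl}\langle t,t'\rangle^D$. By Lemma \ref{prim}, the system converges in law to the Gaussian system with this covariance. The zeros of the latter are almost surely nondegenerate, and their expected number is $D^{k/2}$, by the theorem of Kostlan and Shub--Smale \cite{kos,ss}. The number of zeros is locally constant near a nondegenerate system, and by B\'ezout's theorem it is almost surely at most $D^k$. Therefore
\begin{equation}\label{kss}
\mathcal H^{n-k}(\mathcal N(Q))=(D^{k/2}+o(1))\,|\Sp^{n-k}|.
\end{equation}

It remains to turn the family into a sweepout. Let $Q'$ and $Q''$ be generic $k$-tuples of forms close to $Q$. The smooth cycle $\mathcal N(Q')+\mathcal N(Q'')$ bounds a chain carried by $\bigcup_{0\le s\le1}\mathcal N((1-s)Q'+sQ'')$. This is a semialgebraic set of bounded complexity and of dimension at most $n-k+1$, contained in a small neighborhood of $\mathcal N(Q)$. Almost every great $(k-1)$-sphere misses $\mathcal N(Q)$. By Crofton's formula, the mass of the chain therefore tends to $0$ as $Q',Q''\to Q$.

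So the cycles $\mathcal N(Q')$, whose masses are bounded, converge in the flat norm to a cycle $\Phi(Q)$. It depends continuously on $Q$, and only through its span. It is a rectifiable mod $2$ cycle supported in $\mathcal N(Q)$, so its mass is at most \eqref{kss}. Crofton's formula also excludes concentration of mass. Over a generic $k$-cycle $Y$ in the Grassmannian, the family sweeps out the sphere with degree $\#\{E\in Y:f(y)\in E\}$ mod $2$, for generic $y$. This is the value on $Y$ of the class $\alpha$ of Example \ref{grass}. Hence $\Phi^*\bar\alpha=\alpha$, and $\Phi$ is a $p$-sweepout. This proves Part II of Theorem \ref{volumes}. \qed

\section{Comparison with the Laplace spectrum}

We now prove Theorem \ref{codimone}. In this section $k=1$, constants are universal, and $L^2$ norms refer to $\mu$.

\subsection{The lower bound}
We combine the Borsuk--Ulam theorem with Ledoux's proof of Buser's inequality \cite{ledoux}. Each cycle $\Phi(x)$ of a $p$-sweepout is the jump set of a function $u:\Sp^n\to\{\pm1\}$, defined up to sign. The two choices form a double cover of $X$ whose class is $\Phi^*\bar\alpha$. Since the $p$-th power of this class is nonzero, every odd continuous map from the cover to $\R^p$ has a zero. So some $u$ is orthogonal to the first $p$ eigenfunctions.

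In nonnegative Ricci curvature, $|\nabla e^{s\Delta}u|\leq\|u\|_\infty/\sqrt{\pi s}$ \cite{bl}. The total variation of $u$ is $2\M(\Phi(x))$. Hence
$$1-e^{-\lambda_pt}\leq1-\langle u,e^{t\Delta}u\rangle=\int_0^t\langle\nabla u,\nabla e^{s\Delta}u\rangle\,ds\leq4\sqrt{\frac t\pi}\ \frac{\M(\Phi(x))}{|\Sp^n|}.$$
With $t=1/\lambda_p$ we get $\omega_{p,1}\geq0.28\sqrt{\lambda_p}\,|\Sp^n|$. Since $\lambda_1=n$ and $|\Sp^n|\geq\sqrt{2\pi/n}\,|\Sp^{n-1}|$, the lower bound follows.

\subsection{The upper bound}
The area of the zero set is not a Lipschitz function of the polynomial. The next lemma yields a Lipschitz majorant which is nearly exact on average.

\begin{lem}\label{zeros}
Let $P\neq0$ be a real trigonometric polynomial of degree at most $D$, with $\nu$ zeros on the circle. For every $b>0$,
$$\frac\nu2\leq\frac b{2\pi}\int_0^{2\pi}\frac{P'^2}{b^2P^2+P'^2}\,d\theta+\frac{D^2}b.$$
\end{lem}

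\begin{proof}
We may assume that the degree is exactly $D$, and count zeros with multiplicity. Write $|P(\theta)|=c\prod_{j=1}^{2D}|1-c_je^{i\theta}|$ with $|c_j|\leq1$. Exactly $\nu$ of the $c_j$ have modulus $1$. The function
$$F(z)=\frac1{2b}\sum_j\frac{1+c_jz}{1-c_jz}$$
has nonnegative real part in the unit disc, and $F(0)=D/b$. On the circle, $F=u+iv$, where $v=P'/(bP)$ and $u\geq0$ has mean $(D-\nu/2)/b$. The map $w\mapsto w/(1+w)$ is bounded and $1$-Lipschitz on the right half-plane. Hence
$$\operatorname{Re}\frac F{1+F}\leq u+\frac{v^2}{1+v^2}.$$
The mean of the left side is $D/(b+D)\geq D/b-D^2/b^2$, and the lemma follows.
\end{proof}

\begin{prop}\label{poly1}
If $\binom{n+D}n\geq Cn^{13}p$, then
$$\omega_{p,1}(\Sp^n)\leq\Big(1+\frac Cn\Big)\sigma\,|\Sp^{n-1}|,\qquad\text{where }\ \sigma^2=\frac{D(D+n-1)}n .$$
\end{prop}

\begin{proof}
Consider the space of all forms of degree $D$, of dimension $N=\binom{n+D}n$. Let $(y,v)$ be a uniformly distributed unit tangent vector of $\Sp^n$. Put $b=n^2\sigma$, $\delta=\sigma/n$ and
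$$F(P)=b\ \E\,\frac{(\partial_vP)^2+\delta^2}{b^2P(y)^2+(\partial_vP)^2+\delta^2}.$$
We have $D^2\leq n\sigma^2$. By Crofton's formula and Lemma \ref{zeros}, the area of the zero set of $P\neq0$ is at most $(F(P)+\sigma/n)\,|\Sp^{n-1}|$. Since $\E(\partial_vP)^2\leq\sigma^2\|P\|_2^2$, we have $\Lip(F)\leq b(b+\sigma)/\delta\leq2n^5\sigma$.

By rotation invariance, the functionals $P\mapsto P(y)$ and $P\mapsto\partial_vP$ are orthogonal, with norms $\sqrt N$ and $\sigma'\sqrt N$ for some $\sigma'\leq\sigma$. Let $P$ be uniform on the unit sphere. Then the pair $(s,t)=(P(y),\partial_vP/\sigma')$ has density at most $\frac1{2\pi}e^{-(1-4/N)t^2/2}$. Integrating first in $s$, we find that the mean of $F$ is at most
$$\frac12\int_\R\sqrt{\sigma^2t^2+\delta^2}\ e^{-(1-4/N)t^2/2}\,dt\leq\frac{\sigma+2\delta}{1-4/N}.$$
Lemma \ref{milman}, with parameter $n^{-6}$, gives a subspace of dimension $p+1$ on whose unit sphere $F\leq(1+C/n)\sigma$. As in Section \ref{upper}, its zero sets define a $p$-sweepout.
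\end{proof}

Let $\lambda_p=d(d+n-1)$. Then $d\geq1$ and $p\leq2\binom{n+d}n$. For an integer $M\geq1$,
$$\binom{n+Md}n\Big/\binom{n+d}n=\prod_{i=1}^n\frac{Md+i}{d+i}\geq\frac1{n+1}\binom{n+M}n.$$
If $M$ is a large universal constant, the right side exceeds $2Cn^{13}$ for every $n\geq2$. So Proposition \ref{poly1} applies with $D=Md$, and $\sigma\leq M\sqrt{\lambda_p/\lambda_1}$. This proves the upper bound.

Finally, fix $n$ and let $p\to\infty$. Then $\sqrt{\lambda_p}\sim(n!\,p/2)^{1/n}$, and we may take $D\sim(Cn^{13}n!\,p)^{1/n}$ in Proposition \ref{poly1}. Therefore
$$0.7\cdot2^{-1/n}\,c_n\leq a(n)\leq\Big(1+\frac Cn\Big)(Cn^{13})^{1/n}c_n,\qquad c_n=\frac{(n!)^{1/n}\,|\Sp^{n-1}|}{\sqrt n\ |\Sp^n|^{(n-1)/n}}.$$
By Stirling's formula $c_n\sim\sqrt{n/e}$. This completes the proof of Theorem \ref{codimone}. \qed

\subsection{Remarks}
On $\Sp^2$, the zero sets of all polynomials of degree at most $d$ form an optimal sweepout \cite{cm}. Nodal sets on the round sphere are among the candidates for asymptotically optimal families named in \cite{lmn}. In high dimension the full polynomial family is far from optimal. It contains a union of $d$ equators, so by Theorem \ref{codimone} its largest area exceeds the width by a factor of at least $c\sqrt{\min\{d,n\}}$.

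Three questions remain open. We do not know the limit of $\omega_{p,k}/\omega_{1,k}$ in the transition ranges, where $p$ is comparable to $n^D$. Theorem \ref{volumes} suggests that $a(n)\sim\sqrt{n/e}$, but Section \ref{poly} requires bounded degree, and we have proved only the upper half of this statement. Finally, Theorem \ref{tubes} concerns the round sphere, and we do not know its analogue for the uniformly convex spheres of \cite{memuc}.

\begin{thebibliography}{99}

\bibitem{alm62} F. Almgren, The homotopy groups of the integral cycle groups, \emph{Topology} 1 (1962).

\bibitem{alm65} F. Almgren, \emph{The theory of varifolds}, mimeographed notes, Princeton, 1965.

\bibitem{as} L. Ambrosio and H. M. Soner, Level set approach to mean curvature flow in arbitrary codimension, \emph{J. Differential Geom.} 43 (1996).

\bibitem{bl} D. Bakry and M. Ledoux, L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, \emph{Invent. Math.} 123 (1996).

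\bibitem{cm} O. Chodosh and C. Mantoulidis, The $p$-widths of a surface, \emph{Publ. Math. IH\'ES} 137 (2023).

\bibitem{ds} A. De and R. Servedio, Efficient deterministic approximate counting for low-degree polynomial threshold functions, \emph{Proc. STOC} (2014).

\bibitem{grfil} M. Gromov, Filling Riemannian manifolds, \emph{J. Differential Geom.} 18 (1983).

\bibitem{grwst} M. Gromov, Isoperimetry of waists and concentration of maps, \emph{Geom. Funct. Anal.} 13 (2003).

\bibitem{guth} L. Guth, Minimax problems related to cup powers and Steenrod squares, \emph{Geom. Funct. Anal.} 18 (2009).

\bibitem{gl} L. Guth and Y. Liokumovich, Parametric inequalities and Weyl law for the volume spectrum, arXiv:2202.11805.

\bibitem{kane} D. Kane, A structure theorem for poorly anticoncentrated polynomials of Gaussians and applications to the study of polynomial threshold functions, \emph{Ann. Probab.} 45 (2017).

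\bibitem{kla17} B. Klartag, Convex geometry and waist inequalities, \emph{Geom. Funct. Anal.} 27 (2017).

\bibitem{kla18} B. Klartag, Eldan's stochastic localization and tubular neighborhoods of complex-analytic sets, \emph{J. Geom. Anal.} 28 (2018).

\bibitem{kos} E. Kostlan, On the distribution of roots of random polynomials, in \emph{From Topology to Computation}, Springer, 1993.

\bibitem{krylov} N. V. Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.

\bibitem{laz} A. Lazer and S. Solimini, Nontrivial solutions of operator equations and Morse indices of critical points of min-max type, \emph{Nonlinear Anal.} 12 (1988).

\bibitem{ledoux} M. Ledoux, A simple analytic proof of an inequality by P. Buser, \emph{Proc. Amer. Math. Soc.} 121 (1994).

\bibitem{lmn} Y. Liokumovich, F. C. Marques and A. Neves, Weyl law for the volume spectrum, \emph{Ann. of Math.} 187 (2018).

\bibitem{mk} J. Marx-Kuo, The $p$-widths of the hemisphere, arXiv:2603.17734.

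\bibitem{memwst} Y. Memarian, On Gromov's waist of the sphere theorem, arXiv:0911.3972.

\bibitem{memuc} Y. Memarian, A lower bound on the waist of unit spheres of uniformly convex normed spaces, \emph{Compos. Math.} 148 (2012).

\bibitem{ms} V. Milman and G. Schechtman, \emph{Asymptotic Theory of Finite Dimensional Normed Spaces}, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem{np} I. Nourdin and G. Peccati, \emph{Normal Approximations with Malliavin Calculus}, Cambridge University Press, 2012.

\bibitem{nup} D. Nualart and G. Peccati, Central limit theorems for sequences of multiple stochastic integrals, \emph{Ann. Probab.} 33 (2005).

\bibitem{nurser} C. Nurser, \emph{Low min-max widths of the round three-sphere}, Ph.D. thesis, Imperial College London, 2016.

\bibitem{pitts} J. Pitts, \emph{Existence and Regularity of Minimal Surfaces on Riemannian Manifolds}, Princeton University Press, 1981.

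\bibitem{ss} M. Shub and S. Smale, Complexity of Bezout's theorem II: volumes and probabilities, in \emph{Computational Algebraic Geometry}, Birkh\"auser, 1993.

\bibitem{st} H. M. Soner and N. Touzi, A stochastic representation for mean curvature type geometric flows, \emph{Ann. Probab.} 31 (2003).

\bibitem{staffa} B. Staffa, Weyl law for $1$-cycles, arXiv:2410.23192.

\bibitem{sun} A. Sun, Widths of two-dimensional tori and their finite quotients, arXiv:2611.41775.

\bibitem{weylk} \emph{Weyl law for the $p$-width of $k$-cycles}, preprint, arXiv:2612.08553.

\end{thebibliography}

\end{document}
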